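\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcounter{itm}[section]
\renewcommand{\theitm}{\thesection.\arabic{itm}}
\newcommand{\itm}[1]{\par\bigskip\noindent\refstepcounter{itm}{\bf \theitm\ \ #1}\ }
\newcommand{\vn}{\par\medskip\noindent}
\newcommand{\pf}{\par\smallskip\noindent{\bf Proof.}\ }
\newcommand{\B}{\hfill$\square$}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zone}{\widehat{\mathbb Z}(1)}
\newcommand{\Mb}{\overline M}

\begin{document}
\sloppy

\title{Fundamental groups of stable rational curves\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In characteristic zero, the admissible fundamental group of a pointed stable curve of genus zero remembers only the number of marked points. In characteristic $p$ it varies with the curve. Yang's \emph{Homeomorphism Conjecture} \cite{Y1} predicts that these groups recover the whole compactified moduli space, boundary included, as a topological space up to Frobenius equivalence. We prove this in genus zero, for every $p$ and any number of marked points. We deduce it from a criterion for one such group to be a quotient of another.

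\vn
Let $\FF=\overline{\FF}_p$ and $n\ge3$. A \emph{point} $\xi$ of the $\FF$-scheme $\Mb_{0,n}$ need not be closed. We write $\pi(\xi)$ for the admissible fundamental group of the geometric fiber at $\xi$; for a smooth curve this is the tame fundamental group. The group $\Gamma=S_n\times{\rm Gal}(\FF/\FF_p)$ acts on the set of points.

Each vertex $v$ of the dual tree of $\xi$ corresponds to a component with its special points, and so to a point $\xi_v$ of a moduli space of smooth marked lines over $\FF$. We write
\begin{itemize}
\item $\xi\approx\eta$ if $\xi$ and $\eta$ have the same dual tree and $\xi_v=\eta_v$ for all $v$;
\item $\xi\succeq\eta$ if $\eta$ can be reached from $\xi$ in finitely many steps, each of which is a specialization or an equivalence $\approx$.
\end{itemize}
We call $\xi$ and $\eta$ \emph{Frobenius equivalent} if $\sigma\xi\approx\eta$ for some $\sigma\in\Gamma$. Our results are these:
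\begin{description}
\item[\ref{surj}] there is a surjection $\pi(\xi)\to\pi(\eta)$ if and only if $\sigma\xi\succeq\eta$ for some $\sigma\in\Gamma$;
\item[\ref{isom}] the groups $\pi(\xi)$ and $\pi(\eta)$ are isomorphic if and only if $\xi$ and $\eta$ are Frobenius equivalent;
\item[\ref{homeo}] the finite quotients of the groups $\pi(\xi)$ determine the topology of $\Mb_{0,n}$ modulo Frobenius equivalence;
\item[\ref{anygenus}] in any arithmetic genus, the group of a stable curve with rational components determines the moduli of these components.
\end{description}

\vn
{\bf What happens at the boundary.} One might expect every surjection to reflect a specialization. This is false, even when the source is smooth; see \ref{ex2}. Once a node has formed, the group no longer sees algebraic relations between the moduli on its two sides, and the two sides can go on to specialize independently. The group does see which moduli can be reached together \emph{at the moment the node forms}. So we cannot treat the components one at a time. We attach a local ring to each component of the target, and we prove a relation between the rings of adjacent components (Theorem \ref{family}). The chain of specializations is read off from this relation.

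\vn
{\bf Method.} We use explicit tame polynomials whose critical points are the elements of a finite field, and whose critical values are arbitrary except that their sum is nonzero. Their existence detects linear relations among marked points. Their fibers supply new marked points, and with these we can invert a linear expression while keeping the information already obtained. Inversion and addition then give multiplication.

\vn
{\bf Earlier work.} For smooth curves the isomorphism problem was posed by Tamagawa \cite{T1}, who solved it for closed points of $M_{0,n}$ in \cite{T2}. Hu, Yang and Zong \cite{HYZ} treated surjections whose source is such a point. Yang \cite{Y1} treated closed points of $\Mb_{0,n}$ as source, which gives the Homeomorphism Conjecture for $n=4$. We depend on the theorem of \cite{Y1} that surjections respect inertia, which extends results of \cite{T2} and \cite{HYZ}. The idea of detecting $\FF_p$-linear relations among marked points, and of applying this on Kummer coverings, is Tamagawa's. He uses generalized Hasse--Witt invariants; Lemmas \ref{linear} and \ref{const} are versions of his results with a different proof. That inseparable terms can move branch points while ramification points stay fixed is a phenomenon studied by Osserman \cite{Os}. The identity in \ref{hua} is Hua's \cite{Hua}.

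In \cite{Y1} Frobenius equivalence is described informally, by asking that corresponding components be isomorphic as schemes. Our definition also asks that these isomorphisms respect the special points and act in the same way on $\FF$. Some such precision is necessary; see \ref{ex1}.

\vn
Section \ref{Not} contains our conventions, including those on valued fields and admissible coverings, and states the results that we quote.

\section{A family of tame polynomials}

\itm{Notation.}\label{poly} Let $q\ge4$ be a power of $p$, and put $D=(q-1)^2$. For $c\in\FF_q$ let
$$e_c(y)=\Big(\frac{y^q-y}{y-c}\Big)^{q-1}=\big((y-c)^{q-1}-1\big)^{q-1}.$$
For a family $\lambda=(\lambda_c)_{c\in\FF_q}$ in an $\FF_q$-algebra put
$$f_\lambda=\sum_c\lambda_ce_c,\qquad \kappa(\lambda)=\sum_c\lambda_c,\qquad \kappa'(\lambda)=\sum_c c\lambda_c .$$
Direct computation gives
\begin{equation}\label{basic}
\begin{gathered}
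f_\lambda=\kappa(\lambda)y^D-\kappa'(\lambda)y^{D-1}+\cdots,\qquad
\frac{df_\lambda}{dy}=\kappa(\lambda)(y^q-y)^{q-2},\\
f_\lambda\equiv\lambda_c \pmod{(y-c)^{q-1}}.
\end{gathered}
\end{equation}
So over a field, if $\kappa(\lambda)\ne0$, the map $f_\lambda$ is tame of degree $D$. Its finite ramification points are the $c\in\FF_q$, each of index $q-1$, and $f_\lambda(c)=\lambda_c$. The ramification indices alone force this shape:

\itm{Proposition.}\label{rigid} {\it Let $f$ be a polynomial of degree $D$ over an algebraically closed field, with exactly $q$ finite ramification points, each of index $q-1$. Choose the coordinate so that two of these points are $0$ and $1$. Then they are the elements of $\FF_q$, and $f=f_\lambda$ with $\lambda_c=f(c)$. In particular $\sum_c f(c)\neq0$.}
\pf Let $c_1,\dots,c_q$ be these points and let $P=\prod(y-c_i)$. Choose $g$ of degree at most $q-1$ with $g(c_i^q)=f(c_i)$ for all $i$. Then $f-g(y^q)$ is divisible by $P^{q-1}$ and has degree at most $q(q-1)$. Hence
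$$f=g(y^q)+rP^{q-1}$$
for a scalar $r$, and $r\ne0$ since $p\nmid D$. The monomials $y^{q(q-1)-j}$ with $1\le j\le q-2$ occur neither in $f$ nor in $g(y^q)$, so they do not occur in $P^{q-1}$. Write $P=y^qP^*(1/y)$. We have $P^*(T)^{q-1}\equiv P^*(T)^{-1}$ modulo $T^q$, and therefore $P^*\equiv1$ modulo $T^{q-1}$. Thus $P=y^q+ay+b$, and $P(0)=P(1)=0$ gives $P=y^q-y$. Finally $f-f_\lambda$ is divisible by $P^{q-1}$ and has degree at most $D<q(q-1)$, so it is zero. \B

\itm{Lemma.}\label{adm} {\it Over a valued field, suppose that $|\lambda_c|\le1$ for all $c$ and that $\kappa(\lambda)\neq0$.

{\rm(i)} If $|\kappa(\lambda)|=1$, then $f_\lambda$ is admissible.

{\rm(ii)} If $|\kappa(\lambda)|<1$, and both $0$ and $1$ occur among the $\lambda_c$, then $f_\lambda$ is not admissible.}
\pf (ii) The reduction of $f_\lambda$ is nonconstant with zero derivative.

(i) Consider the closed disc with center $a$ and radius $\rho$, and write $f_\lambda(a+Y)-f_\lambda(a)=\sum_{j\geq1} a_jY^j$. We must show that $\max_j|a_j|\rho^j$ is attained at some $j$ prime to $p$.

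If the disc contains the unit disc, take $a=0$; the maximum is $\rho^D$, attained at $j=D$. If it contains exactly one $c\in\FF_q$, then $\rho<1$; take $a=c$, and the maximum is $\rho^{q-1}$, attained at $j=q-1$. Otherwise let $\rho'>\rho$ be the distance from $a$ to $\FF_q$. The disc of radius $\rho'$ about $a$ is of one of the first two kinds, and in both cases its maximum equals $|a^q-a|^{q-2}\rho'=|a_1|\rho'$. So $j=1$ attains the maximum at radius $\rho'$, and hence also at radius $\rho$. \B

\vn
We shall also prescribe the values of $f_\lambda$ at some unramified points. Let $z\in\FF_{q^2}\setminus\FF_q$ and $\delta=z^q-z$. Then $\delta^{q-1}=-1$, so
\begin{equation}\label{atz}
e_c(z)=-1+\frac{\delta}{z^q-c},\qquad \frac{df_\lambda}{dy}(z)=-\frac{\kappa(\lambda)}{\delta}.
\end{equation}

\itm{Lemma.}\label{labels} {\it Fix $h,m\ge1$, and let $q$ be sufficiently large. Let $z_1,\dots,z_m\in\FF_{q^2}\setminus\FF_q$ have distinct minimal polynomials over $\FF_q$. Put
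$$G=\FF_p\times\FF_q\times(\FF_{q^2})^m,\qquad w(c)=\big(1,c,e_c(z_1),\dots,e_c(z_m)\big)\in G.$$
Then for any $w_1,\dots,w_h\in G$ there are disjoint subsets $C_1,\dots,C_h$ of $\FF_q$ with $\sum_{c\in C_i}w(c)=w_i$ for all $i$. Moreover, for each $j$ the elements $1/(c-z_j)$, $c\in\FF_q$, span $\FF_{q^2}$ over $\FF_p$.}
\pf Let $\ell:G\to\FF_p$ be a nonzero linear form. By (\ref{atz}) we have $\ell(w(c))=a+{\rm Tr}_{\FF_q/\FF_p}\,g(c)$, where $a\in\FF_p$ and
$$g(Y)=bY+\sum_j\Big(\frac{b_j}{z_j^q-Y}+\frac{b_j^q}{z_j-Y}\Big)\in\FF_q(Y).$$
If $g=0$ then $a\ne0$. Otherwise $g$ has between $1$ and $2m+1$ poles, all simple, and by \ref{weil} the function $\ell(w(c))$ has at most $q/p+4m\sqrt q+1$ zeros. So for large $q$ it is nonzero for at least $q/3$ values of $c$.

By orthogonality of characters, the number of systems $(C_i)$ as required is
$$|G|^{-h}\sum_{\chi_1,\dots,\chi_h\in\widehat G}\ \prod_i\overline{\chi_i(w_i)}\ \prod_{c\in\FF_q}\Big(1+\sum_i\chi_i(w(c))\Big).$$
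The trivial characters contribute $(h+1)^q$ to the sum. A sum of $h+1$ $p$-th roots of unity, not all equal, has modulus at most $\vartheta(h+1)$, where $\vartheta<1$ depends only on $p$ and $h$. So the other terms contribute at most $|G|^h\vartheta^{q/3}(h+1)^q$ in modulus. Since $|G|=pq^{2m+1}$, the number is positive for large $q$.

For the last assertion take $w_1$ with first coordinate $0$, use (\ref{atz}), and conjugate over $\FF_q$. \B

\section{Pairs of marked lines}

\itm{Definition.}\label{pair} A \emph{pair} $X$ consists of two lines $X_1,X_2$ over valued fields $K_1,K_2$, marked by the same set $S$ with $|S|\geq 3$, a surjection $\varphi:\Pi(X_1)\to\Pi(X_2)$, and an isomorphism $\iota$ between the groups of roots of unity of $K_1$ and $K_2$, such that $\varphi\circ i_s$ is conjugate to $i_s\circ\iota$ for every $s\in S$.

\vn
Forgetting some marked points gives a pair again: divide by their inertia groups. Next let $Y_2\to X_2$ be an admissible covering of genus zero, given by an open subgroup $H$. The subgroup $\varphi^{-1}(H)$ gives an admissible covering $Y_1\to X_1$, which we call its \emph{partner}. On both sides the points over $s$ are the orbits of inertia on one and the same finite set. So they correspond bijectively, with equal ramification indices. Hence $Y_1$ has genus zero, and $Y=(Y_1,Y_2)$, marked by all points over $S$, is a pair with the same $\iota$. We call $Y$ a \emph{covering of the pair} $X$.

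\itm{Notation.} Put $R=K_1\times K_2$. For $x=(x_1,x_2)\in R$ we write
$$|x|:=|x_2|.$$
The absolute value of $K_1$ will be used only in \ref{nodes}.

A \emph{chart} is a pair $t=(t_1,t_2)$ of coordinates on $X_1,X_2$ with their pole at the same marked point. The other marked points have values $t(s)\in R$, whose differences are invertible in $R$. We say that these values are \emph{marked}. A chart is \emph{normalized} if $0$ and $1$ are marked. If $0$ is marked and $\rho>0$, we let $\Lambda(\rho)\subset R$ be the $\FF_p$-span of the marked values $t(s)$ with $|t(s)|\le\rho$.

\itm{Lemma.}\label{linear} {\it If $x\in\Lambda(\rho)$ and $|x|=\rho$, then $x_1\ne0$; that is, $x$ is invertible in $R$.}
\pf For large $q$ write $x=\sum_{c\in\FF_q}\lambda_c$, with each $\lambda_c$ marked and $|\lambda_c|\le\rho$. The second components define a polynomial covering of $X_2$. It is admissible by \ref{adm}(i), applied after division by $x_2$. The critical values of its partner are the first components of the $\lambda_c$. By \ref{rigid} their sum is nonzero. \B

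\itm{Lemma.}\label{nodes} {\it Every edge of the dual tree of the reduction of $X_1$, viewed as a partition of $S$, is an edge for $X_2$.}
\pf Take distinct $s_1,\dots,s_4\in S$, and a chart with $t(s_1)=\infty$ and $t(s_4)=0$. An edge separates $\{s_1,s_2\}$ from $\{s_3,s_4\}$ in the tree of $X_i$ exactly when $|t_i(s_3)|<|t_i(s_2)|$. Suppose that this holds for $i=1$ and fails for $i=2$. Let $\lambda$ take the value $t(s_3)$ once, the value $t(s_2)$ exactly $p$ times, and otherwise the value $0$, with $q>p+1$. The resulting covering of $X_2$ is admissible by \ref{adm}(i). Its partner is described by \ref{rigid}. After division by $t_1(s_2)$ we see from \ref{adm}(ii) that the partner is not admissible, which is a contradiction.

So if $S=S'\sqcup S''$ is an edge for $X_1$, the subtrees spanned by $S'$ and $S''$ in the tree of $X_2$ are disjoint. Each vertex has at least three directions, and so lies in one of these subtrees. They are therefore joined by a single edge. \B

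\itm{Lemma.}\label{const} {\it {\rm(i)} With $\iota(0)=0$, the map $\iota$ is an isomorphism between the algebraic closures of $\FF_p$ in $K_1$ and $K_2$.

{\rm(ii)} In a normalized chart, suppose that $t_1(s)=c$ is algebraic over $\FF_p$ and that $|t(s)|\le1$. Then $|t_2(s)-\iota(c)|<1$.}
\pf Take a normalized chart and $N$ prime to $p$. The covering $y_2^N=t_2$ is admissible. Its partner is cyclic of degree $N$ and branched only at $0$ and $\infty$, so it is $y_1^N=t_1$. The bijection between the fibers over $1$ is equivariant for $\iota:\mu_N\to\mu_N$. After multiplying $y_1$ by a root of unity, all $(\zeta,\iota\zeta)$ with $\zeta\in\mu_N$ are marked. Taking $N=p^k-1$ for all $k$ and applying \ref{linear} with $\rho=1$, we find that $\iota$ is additive. This proves (i).

For (ii), suppose $c\in\FF_Q$ and take $N=(Q^p-1)/(Q-1)$. This is prime to $Q-1$, so $c=\gamma^N$ with $\gamma\in\FF_Q$. As $N>Q^{p/2}$, the $\FF_p$-span of $\mu_N$ is all of $\FF_{Q^p}$. Thus $(\gamma,\iota\gamma)\in\Lambda(1)$ on the covering. There is also a marked value $(\gamma,\gamma')$ over $s$, and $|\gamma'|\le1$. By \ref{linear} we have $|\gamma'-\iota\gamma|<1$. Now take $N$-th powers. \B

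\vn
From here on we identify the two algebraic closures with $\FF$, compatibly with $\iota$. So $\FF\subset R$. Its elements are called \emph{constants}.

\section{The local ring of a component}

\itm{Notation.}\label{L} Let $t$ be a chart, let $a$ be marked with $|a|\le1$, and let $0<\rho\le1$. We put
$$L(a,\rho)=\FF_p\text{-span of }\Big\{\frac1{t(s)-a}\ :\ |t(s)-a|\ge\rho\Big\},$$
where $1/\infty=0$. This is $\Lambda(1/\rho)$ for the chart $1/(t-a)$, so \ref{linear} applies to it.

Let $a\ne a'$ be marked constants, and let $t'=1/(t-a')$ and $a^*=1/(a-a')$. This change of chart maps the open unit disc about $a$ isometrically onto that about $a^*$. Moreover
$$\frac1{t'-a^*}=-\frac{(a-a')^2}{t-a}-(a-a').$$
The space $L(a,\rho)$ is also the span of the \emph{differences} of its generators, because one of them is $0$. So with primes referring to the chart $t'$,
\begin{equation}\label{change}
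\Lambda'(1)=L(a',1),\qquad L'(a^*,\rho)=(a-a')^2L(a,\rho).
\end{equation}
Discs, here and below, are taken on the second line of the pair.

\itm{Proposition.}\label{step} {\it Let $t$ be a chart on $X$ in which $0$ is marked. Let $\kappa,\kappa'\in\Lambda_X(1)$ with $|\kappa|=1$. Let $a_1,\dots,a_m$ be marked values with $|a_j|\le1$, repetitions allowed, and let $F_0\subset\FF$ be a finite field. Then there are a covering $Y$ of $X$ with a normalized chart, distinct marked constants $z_j$ on $Y$, and nonzero constants $\gamma_j$, such that:

{\rm(i)} $z_j$ maps to $a_j$, and the open unit disc about $z_j$ maps isometrically onto that about $a_j$;

{\rm(ii)} $L_Y(z_j,\rho)\supset\gamma_j\big(\kappa L_X(a_j,\rho)+F_0\big)$ for all $0<\rho\le1$;

{\rm(iii)} $\kappa'/\kappa\in\Lambda_Y(1)$.}
\pf Let $x_1,\dots,x_h\in R$ be the nonzero marked values with $|x_i|\le1$. Write $\kappa=\sum n_ix_i$ and $\kappa'=\sum n_i'x_i$ with $n_i,n_i'\in\FF_p$. Put $n_{ij}=1$ if $x_i=a_j$, and $n_{ij}=0$ otherwise. Take $q$ large with $F_0\subset\FF_q$, and apply \ref{labels} with
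$$w_i=(n_i,n_i',n_{i1},\dots,n_{im}).$$
Let $\lambda_c=x_i$ for $c\in C_i$, and $\lambda_c=0$ for the remaining $c$. The polynomial $f=f_\lambda\in R[y]$ satisfies
$$\kappa(\lambda)=\kappa,\qquad \kappa'(\lambda)=\kappa',\qquad f(z_j)=a_j.$$
Its second component defines an admissible covering $Y_2\to X_2$, by \ref{adm}(i).

{\it The partner is the first component of $f$.} Choose the coordinate $y_1$ on $Y_1$ so that the points corresponding to $0,1,\infty\in Y_2$ are $0,1,\infty$. By \ref{rigid} the finite ramification points of $Y_1$ are the elements of $\FF_q$. By \ref{const}(ii), applied to $Y$, the point $c\in\FF_q$ of $Y_1$ corresponds to the point $c$ of $Y_2$. So its image is the first component of $\lambda_c$, and \ref{rigid} gives the assertion.

The second component of $f$ has integral coefficients and unit leading coefficient, and by (\ref{atz}) its derivative at $z_j$ is a unit. This gives the isometry in (i). The point $z_j$ of $Y_1$ lies over $a_j$. The corresponding point of $Y_2$ lies over $a_j$ too, so it is integral, and by \ref{const}(ii) it lies in the open unit disc about $z_j$. It is therefore equal to $z_j$. Thus the constant $z_j$ is marked, and (i) holds.

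Let $x$ be a marked value on $X$ with $|x-a_j|\ge\rho$. The logarithmic derivative of $f-x$ at $z_j$ gives the following identity in $R$, where points are counted with their ramification index:
$$\sum_{s'\text{ over }x}\frac1{y(s')-z_j}=\frac{\gamma_j\kappa}{x-a_j},\qquad \gamma_j=\frac{-1}{z_j^q-z_j}.$$
By (i), all these $s'$ satisfy $|y(s')-z_j|\ge\rho$. So $L_Y(z_j,\rho)$ contains $\gamma_j\kappa L_X(a_j,\rho)$. As the elements of $\FF_q$ are marked, it also contains $\FF_{q^2}\supset\gamma_jF_0$, by \ref{labels}. This proves (ii).

By (\ref{basic}) the sum of the roots of $f$ is $\kappa'/\kappa$. These roots are marked and have absolute value at most $1$. This proves (iii). \B

\itm{Definition.} A subring $O\subset R$ is \emph{good} if it contains $\FF$, all its elements satisfy $|x|\le1$, and those with $|x|=1$ are invertible in $O$.

\vn
A good ring is local, with maximal ideal $\{x\in O:|x|<1\}$. An intersection of good rings is good. We write $t(s)\in\PP^1(O)$ if $t(s)\in O$ or $1/t(s)\in O$.

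\itm{Lemma.}\label{hua} {\it Let $U\subset R$ be an additive group containing $\FF$. Suppose that $|x|\le1$ for all $x\in U$, and that every $x\in U$ with $|x|=1$ has an inverse in $U$. Then there is a good ring $O\supset U$ such that $x^p\in U$ for all $x\in O$.}
\pf Let $a,b\in U$ with $|a|=1$. If $|b|=|1-ab|=1$, then
$$a^2b=a-\big(a^{-1}+(b^{-1}-a)^{-1}\big)^{-1}\in U.$$
For arbitrary $b$, these conditions hold for both $b+c$ and $c$, for all but finitely many constants $c$. So $a^2U\subset U$.

The set $E=\{x\in R:xU\subset U\}$ is a ring contained in $U$, and we have shown that it contains $a^2$ whenever $a\in U$ and $|a|=1$. In particular $\FF\subset E$. Given any $a\in U$, choose a constant $c$ with $|a+c|=|a+c+1|=1$. If $p=2$, then $a^2=(a+c)^2+c^2\in E$. If $p$ is odd, then $2a=(a+c+1)^2-(a+c)^2-2c-1\in E$. In both cases $a^p\in E$.

Hence $b^p\in E$ for every $b$ in the ring $B$ generated by $U$. If moreover $|b|=1$, then $b^p$ has an inverse in $U$. So $b$ is invertible in $R$, and $b^{-p}=b^p(b^{-p})^2\in E$. Take $O=\{b'/b: b,b'\in B,\ |b|=1\}$. \B

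\itm{Theorem.}\label{ring} {\it Let $t$ be a normalized chart on a pair $X$, and let $0<\rho\le1$. There is a good ring $O$ with the following properties.

{\rm(i)} $t(s)\in\PP^1(O)$ for all $s\in S$.

{\rm(ii)} For any $\alpha_1,\dots,\alpha_r\in O$ there are a covering $Y$ with a normalized chart, a marked constant $z$ over $0$, and a constant $\gamma\ne0$, such that the open unit disc about $z$ maps isometrically onto that about $0$, and
$$L_Y(z,\rho)\supset\gamma\Big(L_X(0,\rho)+\sum_i\FF_p\alpha_i^p\Big).$$}
\pf Put $\rho_0=\rho_1=1$ and $\rho_2=\rho$. Call a triple $(W_0,W_1,W_2)$ of finite subgroups of $R$ \emph{attained} if there is a covering $Y$ with a normalized chart and marked constants $z_0,z_1,z_2$, not necessarily distinct, such that:
\begin{itemize}
\item each $L_Y(z_j,\rho_j)$ contains a nonzero constant multiple of $W_j$;
\item $z_2$ lies over $0$, and the open unit disc about $z_2$ maps isometrically onto that about $0$.
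\end{itemize}
The triple $\big(L_X(0,1),L_X(1,1),L_X(0,\rho)\big)$ is attained by $X$ itself.

\vn
{\bf Claim.} {\it Suppose $(W_j)$ is attained. Let $\alpha\in W_i$ with $i\in\{0,1\}$ and $|\alpha|=1$, and let $F_0\subset\FF$ be a finite field. Then $\alpha$ is invertible, and $(W_j+F_0\alpha^{-1})$ is attained.}

\vn
Invertibility follows from \ref{linear}. We apply \ref{step} three times, each time with a finite field that contains $F_0$ and all constant factors met so far. In this paragraph ``contains'' means ``contains a nonzero constant multiple of''.

First take $\kappa=\kappa'=1$ and the four points $z_0,z_1,z_2,z_i$. We get distinct marked constants $z_0',\dots,z_3'$ such that $L(z_j',\rho_j)$ contains $W_j$ for $j\le2$, and $L(z_3',1)$ contains $W_i+\FF_p$. Pass to the chart $1/(y-z_3')$. By (\ref{change}) the first three points remain constants and keep this property, while $\gamma\alpha,\gamma\in\Lambda(1)$ for some constant $\gamma\ne0$.

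Next take $\kappa=\gamma\alpha$, $\kappa'=\gamma$ and these three points. We get marked constants $z_j''$ such that $L(z_j'',\rho_j)$ contains $\alpha W_j+F_0$. By \ref{step}(iii) we now have $\alpha^{-1}\in\Lambda(1)$.

Finally take $\kappa=\kappa'=\alpha^{-1}$ and the points $z_j''$. The new spaces contain $W_j+F_0\alpha^{-1}$. The condition on discs is kept at each stage. This proves the claim.

\vn
Start with the triple attained by $X$, and note that $1\in L_X(0,1)$. Apply the claim repeatedly, in such a way that every pair $(\alpha,F_0)$ that becomes available is eventually used. Let $U_0,U_1,U_2$ be the unions of the resulting increasing sequences. Taking $\alpha=1$ shows that they contain $\FF$.

If $\alpha\in U_0\cup U_1$ and $|\alpha|=1$, then $\alpha^{-1}$ lies in all three groups, and hence so does $\alpha$. If $|\alpha|<1$, the same applies to $1+\alpha$. Thus $U_0=U_1\subset U_2$, and $U=U_0$ satisfies the hypotheses of \ref{hua}. Let $O$ be the ring given there. Property (ii) holds since $\alpha_i^p\in U_2$. If $|t(s)|\ge1$, then $1/t(s)\in U_0$. If $|t(s)|<1$, then $1/(t(s)-1)\in U_1$ is a unit of $O$. This proves (i). \B

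\itm{Notation.} Let $v$ be a vertex of the tree of $X_2$. A \emph{chart at $v$} is a normalized chart for which $0,1,\infty$ lie in distinct directions at $v$. By \ref{ring} there is a smallest good ring $O$ with $t(s)\in\PP^1(O)$ for all $s$. We denote it by $O_v(X)$. It is countable. It does not depend on the chart at $v$, because ${\rm PGL}_2(O)$ is transitive on triples in $\PP^1(O)$ with distinct reductions.

\section{Crossing a node}

By the tree of a pair we mean that of its second line. We now compare the rings of adjacent vertices.

\itm{Definition.}\label{param} Let $(u,v)$ be an oriented edge. Take a chart $t$ at $u$ in which $0$ lies on the side of $v$. Take a marked value $\varepsilon$ on the side of $v$, in a direction at $v$ different from that of $0$. We call $\varepsilon$ a \emph{parameter} of $(u,v)$.

\vn
Then $t/\varepsilon$ is a chart at $v$, and $v$ is the Gauss point of the disc $|t|\le|\varepsilon|$. Therefore
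\begin{equation}\label{sides}
1/t(s)\in O_u\ \text{ on the side of }u,\qquad t(s)\in\varepsilon O_v\ \text{ on the side of }v.
\end{equation}
The chart $\varepsilon/t$ shows that $\varepsilon$ is also a parameter of $(v,u)$. It lies in the maximal ideals of both $O_u$ and $O_v$.

\itm{Lemma.}\label{funct} {\it Let $Y$ be a covering of the pair $X$.

{\rm(i)} If the vertex $u'$ lies over $u$, then $O_u(X)\subset O_{u'}(Y)$.

{\rm(ii)} Let the edge $(u',v')$ lie over $(u,v)$, with parameters $\varepsilon'$ and $\varepsilon$. Then $\varepsilon\in\varepsilon'A$, where $A$ is the ring generated by $O_{u'}(Y)$ and $O_{v'}(Y)$.}
\pf Take charts $t$ at $u$ and $y$ at $u'$; in case (ii) take those defining the parameters. Put $O'=O_{u'}(Y)$. To a marked point $s'$ of $Y$ attach the polynomial $y-y(s')$ if $|y(s')|\le1$, and $1-y/y(s')$ otherwise. For $x=t(s)$, let $H_x\in O'[y]$ be the product of these polynomials over the fiber of $s$, with multiplicities.

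On each side the covering is a scalar multiple of $H_0/H_\infty$. Hence
$$H_x=a_xH_0-b_xH_\infty\quad\text{with } a_x,b_x\in R,\qquad x=\frac{b_x\,a_1}{a_x\,b_1}.$$
Since $u'$ lies over $u$, the map $Y_2\to X_2$ has nonconstant reduction in these charts. So the reductions of $H_x$ and $H_{x'}$ are linearly independent exactly when $x$ and $x'$ lie in different directions at $u$. In particular some $2\times2$ minor of the coefficients of $H_0$ and $H_\infty$ is a unit of $O'$. By Cramer's rule $a_x,b_x\in O'$. At least one of them is a unit, and both are units for $x=1$. Thus $x\in\PP^1(O')$, which proves (i).

For (ii), let $m$ be the order at $y=0$ of the reduction of $H_\infty$. The coefficient of $y^m$ in $H_\infty$ is a unit of $O'$. The reduced map sends $0$ to $0$, so the reductions of $H_0$ and $H_\varepsilon$ have order greater than $m$. By (\ref{sides}), each of $H_0$ and $H_\varepsilon$ therefore has more than $m$ factors $y-y(s')$ with $y(s')\in\varepsilon'O_{v'}(Y)$. Their coefficients of $y^m$ lie in $\varepsilon'A$. Comparing these coefficients in $H_\varepsilon=a_\varepsilon H_0-b_\varepsilon H_\infty$ gives $b_\varepsilon\in\varepsilon'A$. Then $|b_\varepsilon|<1$, so $a_\varepsilon$ is a unit, and $\varepsilon\in\varepsilon'A$. \B

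\itm{Theorem.}\label{family} {\it Let $X$ be a pair with tree $T$. There are good rings $A_v\supset O_v(X)$, one for each vertex of $T$, such that
$$(\varepsilon\alpha)^p\in A_v$$
for every oriented edge $(u,v)$, every parameter $\varepsilon$ of it, and every $\alpha\in A_u$.}
\pf We consider coverings $Y$ together with a lift of $T$ to the tree of $Y$, and we write $O_v(Y)$ for the ring at the lift of $v$.

\vn
{\bf Claim.} {\it Given such a $Y$, an edge $(u,v)$ of $T$ with parameter $\varepsilon$, and $\alpha\in O_u(Y)$, there is a covering $Z$ of $Y$, with a compatible lift of $T$, such that $(\varepsilon\alpha)^p\in O_v(Z)$.}

\vn
Let $\varepsilon'$ be a parameter of the lifted edge, and put $\rho=|\varepsilon'|$. By \ref{funct}(ii) we can write
$$\varepsilon\alpha=\sum_i\varepsilon'\alpha_i\beta_i,\qquad \alpha_i\in O_u(Y),\quad\beta_i\in O_v(Y).$$
Apply \ref{ring} to $Y$, in the chart defining $\varepsilon'$; the ring given there contains $O_u(Y)$. We obtain a covering $Z$ with a chart $y$, and constants $z$ and $\gamma$, such that $L_Z(z,\rho)$ contains $\gamma/\varepsilon'$ and all $\gamma\alpha_i^p$.

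By the condition on discs, the annulus $\rho<|y-z|<1$ is an edge of $Z$ over the lifted edge of $Y$. By \ref{valued} this choice extends to a compatible lift of $T$. Let $z+\omega$ be the marked value over $\varepsilon'$ in the open unit disc about $z$. Then $|\omega|=\rho$, and $(y-z)/\omega$ is a chart at the lift of $v$. Hence
$$\omega L_Z(z,\rho)\subset O_v(Z).$$
The element $\omega\gamma/\varepsilon'$ has absolute value $1$, so it is a unit of $O_v(Z)$. Dividing $\omega\gamma\alpha_i^p$ by it gives $\varepsilon'\alpha_i^p\in O_v(Z)$. Also $\varepsilon',\beta_i\in O_v(Z)$, by \ref{funct}(i). Thus
$$(\varepsilon\alpha)^p=\sum_i(\varepsilon')^{p-1}(\varepsilon'\alpha_i^p)\beta_i^p\in O_v(Z),$$
which proves the claim.

\vn
All the rings involved are countable. So we can build a tower $X=Y^{(0)}\leftarrow Y^{(1)}\leftarrow\cdots$ in which every instance of the claim that arises at some stage is settled at a later stage. By \ref{funct}(i) the rings $O_v(Y^{(k)})$ increase with $k$. Let $A_v$ be their union. \B

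\section{Surjections and the topology of the moduli space}

We first turn the rings of \ref{family} into a chain of specializations. Fundamental groups play no part in this step.

\itm{Lemma.}\label{glue} {\it Suppose that every edge of $\xi$ is an edge of $\eta$. For each vertex $v$ of $\xi$ choose $S_v\subset S$ with exactly one point in each direction at $v$. If $\xi|S_v\succeq\eta|S_v$ for all $v$, then $\xi\succeq\eta$.}
\pf Both points lie in the closed stratum $\prod_v\Mb_{S_v}$, whose projections are the restrictions to the $S_v$. Two points of this product are $\approx$-equivalent if their projections are. Given points $\zeta_v$ of the factors, the product of their closures is irreducible, because $\FF$ is algebraically closed. Its generic point has projections $\zeta_v$, and it specializes when one of the $\zeta_v$ does. So we may replace $\xi$ by such a generic point and carry out the chains in the factors one after another. We end at a point equivalent to $\eta$. \B

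\itm{Proposition.}\label{chain} {\it Let $\xi$ be the moduli point of a smooth $S$-marked line $C$ over a field $k\supset\FF$. Let $\eta$ be that of a stable $S$-marked curve of genus zero over a field $k'\supset\FF$, with tree $T$. Define charts at vertices of $T$ and parameters of edges of $T$ as before, using coordinates on $C$. Suppose we have local $\FF$-subalgebras $A_v\subset k$ and local $\FF$-homomorphisms $\theta_v:A_v\to k'$ such that:

{\rm(a)} for a chart $t$ at $v$, each $t(s)$ lies in $\PP^1(A_v)$, and $\theta_v$ maps it to the position of $s$ on the component $v$;

{\rm(b)} $(\varepsilon\alpha)^p\in A_v$ for every edge $(u,v)$, every parameter $\varepsilon$ of it, and every $\alpha\in A_u$.

\noindent Then $\xi\succeq\eta$.}
\pf We use induction on $|S|$. If $T$ has one vertex $v$, then (a) gives a morphism ${\rm Spec}\,A_v\to M_S$ sending the generic point to $\xi$ and the closed point to $\eta$. So assume that $T$ has an edge, and fix one parameter for each edge. By (a), the relations (\ref{sides}) hold with $A$ in place of $O$, and each parameter lies in the maximal ideals at both ends of its edge.

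\vn
{\bf (1)} {\it The product of the parameters is not a unit in the ring $B$ generated by all the $A_v$.}

Choose a root of $T$. For a vertex $u$, consider the subtree formed by $u$ and its descendants. Let $B_u$ be generated by the rings of its vertices, and let $\Delta_u$ be the product of the parameters of its edges. We show, working from the leaves towards the root, that for all large powers $P$ of $p$,
$$(\Delta_u\beta)^P\in A_u\qquad\text{for all }\beta\in B_u,$$
and that this element lies in the maximal ideal if $u$ has a child. For a leaf there is nothing to prove. Otherwise let $u_i$ be the children, with parameters $\varepsilon_i$, and take $P\ge p$ valid for all of them. By additivity we may assume that $\beta=a\prod\beta_i$, with $a\in A_u$ and $\beta_i\in B_{u_i}$. Then
$$(\Delta_u\beta)^{pP}=a^{pP}\prod_i\varepsilon_i^{\,pP-p}\big(\varepsilon_i(\Delta_{u_i}\beta_i)^P\big)^p,$$
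which lies in the maximal ideal of $A_u$ by (b). At the root this shows $\Delta_u\beta\ne1$, proving (1).

\vn
Choose a valuation ring $V$ of $k$ that contains $B$ and has this product in its maximal ideal. Let $\xi'$ be the specialization of $\xi$ defined by $V$. Let $E$ be the set of edges of $T$ whose parameter is not a unit of $V$. It is not empty.

\vn
{\bf (2)} {\it The edges of $\xi'$ are exactly those in $E$.}

By (\ref{sides}), each edge in $E$ is an edge of $\xi'$. The charts at a vertex $v$ of $T$ differ by elements of ${\rm PGL}_2(A_v)\subset{\rm PGL}_2(V)$, so they all define the same component of $\xi'$. Every component arises in this way, since any three marked points lie in distinct directions at some vertex of $T$. If the parameter $\varepsilon$ of $(u,v)$ is a unit of $V$, the charts $t$ and $t/\varepsilon$ define the same component. So $\xi'$ has at most $|E|+1$ components, and (2) follows.

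\vn
{\bf (3)} The vertices of $\xi'$ thus correspond to the connected components $T_i$ of $T$ with the edges in $E$ removed. Choose sets $S_i$ for $\xi'$ as in \ref{glue}. They are smaller than $S$. The curve $\xi'|S_i$ is a smooth marked line over the residue field of $V$, and $\eta|S_i$ has tree $T_i$. For $v\in T_i$, the map from $A_v$ to this residue field has its kernel inside the maximal ideal of $A_v$. So $\theta_v$ factors through the image. These images satisfy (a) and (b) for $\xi'|S_i$ and $\eta|S_i$. By induction $\xi'|S_i\succeq\eta|S_i$, and \ref{glue} gives $\xi\succeq\xi'\succeq\eta$. \B

\itm{Theorem.}\label{surj} {\it Let $\xi,\eta$ be points of $\Mb_{0,n}$. There is a surjection $\pi(\xi)\to\pi(\eta)$ if and only if $\sigma\xi\succeq\eta$ for some $\sigma\in\Gamma$.}
\pf By \ref{facts}(a), neither $\Gamma$ nor $\approx$ changes the isomorphism class of the group. By \ref{facts}(b), a specialization gives a surjection. So the condition is sufficient.

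Conversely, let $\varphi$ be a surjection. By \ref{facts}(c) we can permute the marked points of $\xi$ so that $\varphi\circ i_s$ is conjugate to $i_s\circ\iota_s$, with $\iota_s$ an automorphism of $\Zone$. The description of the abelianization in \ref{facts}(a) shows that all $\iota_s$ equal one $\iota$. By \ref{valued}, smoothings of the two curves form a pair. By \ref{const}(i), $\iota$ comes from an automorphism of $\FF$. After replacing $\xi$ by a Galois conjugate, we may assume that it is the identity.

By \ref{nodes}, every edge of $\xi$ is an edge of $\eta$. Forgetting marked points and using \ref{glue}, we reduce to the case where $\xi$ is smooth. In that case take for $X_1$ the curve $\xi$ itself, with scalars extended to a valued field, and for $X_2$ a smoothing of $\eta$. Let $A_v\subset R$ be the rings of \ref{family}. An element of $A_v$ with first component zero is not invertible, so its second component reduces to zero. Hence reduction of the second component defines a local homomorphism $\theta_v$ on the image of $A_v$ in $K_1$. These images satisfy the hypotheses of \ref{chain}, and $\xi\succeq\eta$. \B

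\itm{Theorem.}\label{isom} {\it We have $\pi(\xi)\cong\pi(\eta)$ if and only if $\xi$ and $\eta$ are Frobenius equivalent.}
\pf Only the necessity remains. Attach to a point $\xi$ the pair of integers
$$\Big(-\#\{\text{edges of }\xi\},\ \sum_v\dim\overline{\{\xi_v\}}\Big),$$
ordered lexicographically. This is invariant under $\Gamma$ and $\approx$. Under a specialization it does not increase, and it stays the same only if the specialization is an equivalence $\approx$. If the groups are isomorphic, \ref{surj} applies in both directions, so $\xi$ and $\eta$ have the same invariant. Then every step of a chain from $\sigma\xi$ to $\eta$ is an equivalence. \B

\vn
Let $\mathfrak M_n$ be the quotient of the topological space $\Mb_{0,n}$ by Frobenius equivalence. Following \cite{Y1}, let $\mathfrak P_n$ be the set of isomorphism classes of the groups $\pi(\xi)$. Its topology is generated by the sets of groups that have a given finite group as a quotient.

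\itm{Theorem}\label{homeo} (the Homeomorphism Conjecture in genus zero). {\it For all $p$ and all $n\geq3$, the map $\mathfrak M_n\to\mathfrak P_n$ given by $\xi\mapsto\pi(\xi)$ is a homeomorphism.}
\pf It is bijective by \ref{isom} and continuous by \ref{facts}(b). Let $Z\subset\Mb_{0,n}$ be closed and stable under Frobenius equivalence, with generic points $\xi_1,\dots,\xi_r$. Let $\eta\notin Z$. By \ref{surj} there is no surjection $\pi(\xi_i)\to\pi(\eta)$.

The group $\pi(\xi_i)$ is topologically finitely generated, so it has only finitely many surjections onto each finite quotient of $\pi(\eta)$. An inverse limit of nonempty finite sets is nonempty. Hence some finite quotient $G_i$ of $\pi(\eta)$ is not a quotient of $\pi(\xi_i)$. By \ref{facts}(b), it is not a quotient at any point of the closure of $\xi_i$. So the groups having all the $G_i$ as quotients form a neighborhood of $\pi(\eta)$ that misses the image of $Z$. This image is therefore closed. \B

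\itm{Remark.} If $\eta$ is smooth, then $\xi\succeq\eta$ just means that $\eta$ is a specialization of $\xi$. So \ref{surj} and \ref{isom} contain the genus zero cases of the weak Hom-version and weak Isom-version conjectures as stated in \cite{HYZ}. The former is phrased for open homomorphisms, but these are surjective here. Indeed, for a subgroup of index $d$, the maximal abelian prime-to-$p$ quotient has rank $d(n-2)+1$.

\itm{Corollary.}\label{anygenus} {\it Let $C$ and $C'$ be pointed stable curves of any arithmetic genus, over algebraically closed fields of characteristic $p$, with isomorphic admissible fundamental groups. Suppose all components of $C$ are rational. Then there is an isomorphism of dual graphs under which corresponding normalized components, with their $m$ special points, define the same point of the $\FF_p$-scheme $M_{0,m}/S_m$.}
\pf By \ref{facts}(d), corresponding components have isomorphic tame fundamental groups and the same type. Apply \ref{isom} to each of them. \B

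\section{Questions left open}

\itm{} Does an analogue of \ref{surj} hold for curves with a component of positive genus? Our argument starts from \ref{rigid}, in which a covering is recognized from its ramification indices alone. We know no substitute for this in positive genus.

\itm{} In \cite{Y1} the conjecture is also stated for the maximal prosolvable quotients. We have no control over the solvability of the coverings $f_\lambda$, and we prove nothing about that version.

\itm{} Theorem \ref{isom} concerns the existence of an isomorphism. For smooth curves, is every outer isomorphism of the groups induced by an isomorphism of the underlying schemes over the algebraic closures of their fields of moduli?

\section{Conventions and quoted results}\label{Not}

\itm{} Fields have characteristic $p$, and homomorphisms of profinite groups are continuous. We put $\Zone=\varprojlim_{p\nmid N}\mu_N$.

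For a finite set $S$ with $|S|\ge3$, we write $\Mb_S\supset M_S$ for the moduli schemes over $\FF$ of stable, respectively smooth, $S$-marked curves of genus zero \cite{Kn}. An edge of the dual tree is identified with the partition of $S$ that it defines. The \emph{directions} at a vertex are the special points of that component. A marked point has a \emph{position} on every component, namely its image when the other components are contracted. For $S'\subset S$ we write $\xi|S'$ for the image of $\xi$ in $\Mb_{S'}$.

\itm{Admissible fundamental groups.}\label{facts} We use the following results.

\vn
(a) The group $\pi(\xi)$ is topologically finitely generated. It depends only on the underlying marked scheme, and it is unchanged by extension of the algebraically closed base field. Each $s\in S$ gives a conjugacy class of inertia maps $i_s:\Zone\to\pi(\xi)$. These identify the maximal abelian prime-to-$p$ quotient with $\Zone^S$ modulo the diagonal. The group $\pi(\xi)$ is the profinite fundamental group of the tree of groups with the tame groups $\pi(\xi_v)$ at the vertices. Its edge groups are $\Zone$, attached by the inertia map on one branch and by its inverse on the other. See \cite{SGA1}, Exp.~XIII, and \cite{Sa}.

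\vn
(b) If $\eta$ is a specialization of $\xi$, there is a surjection $\pi(\xi)\to\pi(\eta)$. For a finite group $G$, the set of $\xi$ such that $G$ is a quotient of $\pi(\xi)$ is open. See \cite{SGA1}, Exp.~XIII, and the continuity theorem of \cite{Y1}.

\vn
(c) A surjection between the admissible fundamental groups of two pointed stable curves of the same type maps every inertia group of a marked point onto such a group. Every inertia group of a marked point of the target is obtained in this way. See \cite{Y1}, Theorem 0.4(i).

\vn
(d) If two pointed stable curves have isomorphic admissible fundamental groups, then there is an isomorphism of their dual graphs under which corresponding normalized components, minus their special points, have isomorphic tame fundamental groups \cite{Y2}. The tame fundamental group of a hyperbolic curve determines its genus and its number of punctures \cite{T2}. We use (d) only in \ref{anygenus}.

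\itm{Smoothings.}\label{valued} A \emph{valued field} $K$ is an algebraic closure of $k((\varpi))$, with $k$ algebraically closed, equipped with its absolute value. The \emph{Gauss point} of a closed disc with radius in $|K^\times|$ is the absolute value on $K(t)$ given by the supremum norm on that disc.

A \emph{covering} of an $S$-marked line $X$ over $K$ is a finite map from a smooth connected curve that is \'etale outside $S$ and tame over $S$. It is \emph{admissible} if it is unramified over every Gauss point. Gauss points have divisible value group and no defect (\cite{BGR}, 5.3.2), so this says that all residue field extensions are separable. We write $\Pi(X)$ for the quotient of the tame fundamental group that classifies admissible coverings.

The vertices of the tree of the stable reduction of $X$ are the Gauss points at which $S$ meets at least three residue classes. Its edges are the open annuli between adjacent vertices. Every stable curve of genus zero over $k$ is the reduction of some $X$, which we call a \emph{smoothing} of it.

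We use the standard comparison of coverings of $X$ with coverings of its reduction; see \cite{Mo}, \S3, and \cite{Sa}. The group $\Pi(X)$ is the admissible fundamental group of the reduction, compatibly with the maps $i_s$. An admissible covering, marked by the preimage of $S$, extends to a finite map of stable models, and the preimage of a node consists of nodes. In particular, if $u'$ is a vertex over $u$, then every edge at $u$ lifts to an edge at $u'$.

\itm{Weil's bound.}\label{weil} Let $g\in\FF_q(Y)$ have exactly $r\ge1$ geometric poles, all simple, and let $\psi$ be a nontrivial additive character of $\FF_q$. Then $|\sum_c\psi(g(c))|\le(2r-2)\sqrt q$, where $c$ runs over the points of $\PP^1(\FF_q)$ that are not poles. See \cite{MM}.

\section{Two examples}

Take $n=6$. Let $[a,b]$ denote the curve with two components that meet at their points $0$, the first marked at $\infty,1,a$ and the second at $\infty,1,b$.

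\itm{The Frobenius twist must be the same on all components.}\label{ex1} Let $a$ and $b$ each generate $\FF_{p^m}$, with $m>720$. The $m^2$ curves $[a^{p^i},b^{p^j}]$ have the same dual tree, and corresponding components are isomorphic as marked schemes. For closed points $\approx$ is equality, and each of their $\Gamma$-orbits has at most $720m$ elements. So by \ref{isom} their fundamental groups are not all isomorphic.

\itm{A surjection without a specialization.}\label{ex2} Let $\lambda,\mu,\varepsilon$ be algebraically independent over $\FF$. Let $\xi$ be the line marked at $\infty,1,\lambda,0,\varepsilon,\varepsilon/\lambda$. Letting $\varepsilon$ tend to $0$ specializes $\xi$ to $[\lambda,\lambda]$. This point is $\approx$-equivalent to $[\lambda,\mu]$, which specializes to every $[a,b]$. So $\pi(\xi)$ surjects onto $\pi([a,b])$ for all $a,b\in\FF\setminus\{0,1\}$.

On the other hand, the closure of $\xi$ is a surface defined over $\FF_p$. Its finitely many $\Gamma$-translates meet the boundary in dimension at most one. So for $(a,b)$ outside a curve, $[a,b]$ is not a specialization of any $\sigma\xi$.

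\end{document}
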